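\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Tr}{Tr}

\title{An inverse theorem for sums of algebraic dilates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

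\begin{abstract}
For arbitrary algebraic numbers $\lambda_1,\dots,\lambda_k$ we describe all large sets $A\subset\C$ for which $|A+\lambda_1A+\dots+\lambda_kA|$ is close to its minimum. Up to an affine map, such a set almost fills the intersection of a periodic set and a convex body, both of an explicit form. For rational dilates we obtain an analogue of Freiman's $3k-4$ theorem with linear error. We also find the optimal rank in Freiman's theorem for sums of dilates. The proof passes to a limit on the adele ring and determines the equality cases of a Brunn--Minkowski type inequality there.
\end{abstract}

\section{Introduction}

Let $k\geq1$, let $\lambda_1,\dots,\lambda_k$ be non-zero complex numbers, and put $\lambda_0:=1$. For a finite set $A\subset\C$ consider the sum of dilates
\[
\Lambda(A):=\lambda_0A+\lambda_1A+\dots+\lambda_kA .
\]

The rational case goes back to Bukh \cite{Bukh}, who showed that
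\[
|q_0A+\dots+q_kA|\geq(|q_0|+\dots+|q_k|)|A|-o(|A|)
\]
for integers $q_i$ without a common divisor. Balog and Shakan \cite{BS} (for $k=1$) and Shakan \cite{Shakan} replaced the error term by a constant. If some $\lambda_i$ is transcendental, then $|\Lambda(A)|/|A|$ tends to infinity with $|A|$, see Konyagin and \L aba \cite{KL} and Conlon and Lim \cite{CLt}.

From now on all $\lambda_i$ are algebraic. Let $K:=\Q(\lambda_1,\dots,\lambda_k)$, let $d$ be its degree and $\cO$ its ring of integers, and let $N$ be the index in $\cO$ of the ideal $\{x\in\cO: x\lambda_i\in\cO\text{ for all }i\}$. Then
\begin{equation}\label{eq:direct}
|\Lambda(A)|\geq H|A|-o(|A|),\qquad\text{where}\quad H:=N\prod_{\sigma:K\to\C}\ \sum_{i=0}^k|\sigma(\lambda_i)|,
\end{equation}
and the constant $H$ is sharp. For $k=1$ this was conjectured by Krachun and Petrov \cite{KP1}, who then proved it for algebraic integers \cite{KP2}. The general case is due to Conlon and Lim \cite{CL}. Error terms for the related problem on sums of linear transformations were recently obtained by Yan \cite{Yan}.

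This paper is about the inverse problem: which sets come close to equality in \eqref{eq:direct}? For $A+A$ the answer is Freiman's $3k-4$ theorem, by which $A$ almost fills an arithmetic progression. The same is true for $A+2\cdot A$, by a theorem of Freiman, Herzog, Longobardi, Maj and Stanchescu \cite{FHLMS}. For $A+q\cdot A$ with $q$ prime, Cilleruelo, Hamidoune and Serra \cite{CHS} determined the large sets attaining the exact minimum, and these are in general not progressions. We are not aware of an earlier description of the nearly extremal sets for general rational dilates, or for any irrational one.

Our answer has a geometric and an arithmetic ingredient. Write $K_\R:=K\otimes\R$ as the product of the archimedean completions $K_v$, each equal to $\R$ or $\C$ with the usual absolute value. For a tuple $t=(t_0,\dots,t_k)$ let $E_t$ be the product of those $K_v$ in which $|\lambda_i|=t_i$ for all $i$. Thus $K_\R=\prod_tE_t$, and $\lambda_i$ acts on $E_t$ as a similarity with ratio $t_i$.

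\begin{definition}
A set $C\subset K_\R$ is an \emph{adapted body} if $C=\prod_tC_t$, where $C_t\subset E_t$ is a compact convex set with non-empty interior and $\lambda_iC_t=t_iC_t$ for all $i$.
\end{definition}

\begin{definition}
A lattice $M\subset K$ (a subgroup isomorphic to $\Z^d$) is \emph{tight} if $[\Lambda(M):M]=N$. For such a lattice put
\[
M_i:=M\cap\lambda_i^{-1}\sum_{j\ne i}\lambda_jM .
\]
A \emph{pattern} is a set $\Gamma=\Gamma_0\cap\dots\cap\Gamma_k$, where $M$ is tight and each $\Gamma_i$ is a non-empty union of cosets of $M_i$ in $M$.
\end{definition}

\begin{rem}
Every fractional ideal is tight. For $A+\lambda A$ with an algebraic integer $\lambda$, tightness means that $\lambda M\subset M$, and a pattern is any non-empty union of cosets of $\lambda M$ in $M$. If $K$ is totally real and no two embeddings give the same tuple $t$, then adapted bodies are boxes. For $A+\sqrt2A$, on the other hand, any convex body in $K_\R=\R^2$ symmetric in the first coordinate axis is adapted.
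\end{rem}

\begin{theorem}\label{thm:main}
For every $\delta>0$ there are $\eps>0$ and $n_0$ with the following property. If $A\subset\C$ satisfies $|A|\geq n_0$ and $|\Lambda(A)|\leq(H+\eps)|A|$, then there are $z,w\in\C$, a pattern $\Gamma$ and an adapted body $C$ such that
\[
A\subset z+w(\Gamma\cap C),\qquad |\Gamma\cap C|\leq(1+\delta)|A|,\qquad |\Lambda(\Gamma\cap C)|\leq(H+\delta)|\Gamma\cap C|.
\]
Conversely, for every pattern $\Gamma$ and every adapted body $C$ we have $|\Lambda(\Gamma\cap LC)|=(H+o(1))|\Gamma\cap LC|$ as $L\to\infty$.
\end{theorem}

The theorem covers every point of $A$. In particular, a nearly extremal set lies entirely in an affine image of $K$. For rational dilates the conclusion can be made linear in the excess.

\begin{theorem}\label{thm:integer}
Let $q_0,\dots,q_k$ be non-zero integers without a common divisor. Put $H:=\sum|q_i|$ and $g_i:=\gcd(q_j:j\ne i)$. There is a constant $T$ such that if $|A|\geq T$ and
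\[
|q_0A+\dots+q_kA|\leq H|A|+b,\qquad 0\leq b\leq|A|/T,
\]
then, for some interval $I$ and some sets $U_i\subset\Z/g_i\Z$, the set $A$ lies in an affine image of
\[
\{x\in I\cap\Z:\ x\bmod g_i\in U_i\text{ for all }i\},
\]
and the latter set has at most $|A|+T(b+1)$ elements.
\end{theorem}

Removing points from the middle of a progression shows that the linear dependence on $b$ cannot be improved.

\begin{corollary}\label{cor:periodic}
The sequence $e(n):=\min_{|A|=n}|q_0A+\dots+q_kA|-Hn$ is eventually periodic.
\end{corollary}

Our last result applies far above the minimum. Fix a $\Z$-basis $\theta_1=1,\theta_2,\dots,\theta_d$ of $\cO$ and put $\cB(L):=\{\sum x_i\theta_i:x_i\in\Z,\ |x_i|\leq L\}$. Conlon and Lim \cite{CL} proved that a subset of $K$ with $|\Lambda(A)|=O(|A|)$ is dense in a progression over $\cO$ of bounded rank. We determine the optimal rank when boundedly many translates are allowed. For $A+A$ this is the Freiman--Bilu theorem \cite{Bilu}.

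\begin{theorem}\label{thm:rank}
For every integer $r\geq0$ and every $\eps>0$ there is a constant $T$ such that any non-empty finite $A\subset\C$ with $|\Lambda(A)|\leq(H^{r+1}-\eps)|A|$ is covered by at most $T$ translates of a set
\[
w_1\cB(L_1)+\dots+w_r\cB(L_r),\qquad w_j\in\C,\qquad\prod_j|\cB(L_j)|\leq T|A|.
\]
\end{theorem}

The threshold $H^{r+1}$ is sharp: take a sum of $r+1$ large extremal sets in directions linearly independent over $K$. The case $r=0$ is \eqref{eq:direct}, which we do not assume and therefore reprove. Our arguments use compactness. They give no explicit constants, and for irrational dilates they give no rate for $\delta$ in terms of $\eps$.

We follow the plan of \cite{KP2}: apply Freiman's theorem, replace $A$ by its local density, and use a continuous inequality. Here the density lives on the adele ring of $K$, whose finite part plays the role of the lattice densities of \cite{CL}. Modelling a sequence of sets in a locally compact group is an idea familiar from Hrushovski \cite{Hr} and Breuillard, Green and Tao \cite{BGT}. The main work lies in finding the equality cases on the adeles and in recovering $A$ from its limit.

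In Section \ref{sec:prelim} we translate patterns into adelic language, prove the converse part of Theorem \ref{thm:main}, and deduce Theorem \ref{thm:integer} and Corollary \ref{cor:periodic}. Section \ref{sec:reduction} reduces Theorems \ref{thm:main} and \ref{thm:rank} to a statement about functions on the adeles, Lemma \ref{lem:adelic}. That lemma is proved in Section \ref{sec:adeles}, independently of the other results.

\section{Preliminary observations}\label{sec:prelim}

\subsection{Blocks and standard sets}

Let $G=K_\R\times G_f$ be the adele ring of $K$; see \cite{Weil} for the basic facts. We write $|\cdot|$ for Haar measure as well as for cardinality. By the product formula, multiplication by an element of $K^*$ preserves the measure on $G$. For $L>0$ define
\[
\iota_L:K\to G,\qquad \iota_L(\xi):=(\xi/L,\xi).
\]
Taking closures in $G_f$ identifies lattices in $K$ with compact open subgroups of $G_f$, and it respects sums, intersections and indices. Counting points in cosets of lattices, we see that for a suitable normalisation of the measure
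\begin{equation}\label{eq:equi}
L^{-d}\sum_{\xi\in K}\varphi(\iota_L(\xi))\longrightarrow\int_G\varphi\qquad(L\to\infty).
\end{equation}
Here $\varphi$ is either continuous with compact support, or the indicator of the product of a convex body and a compact open set.

For $0\leq l\leq k$ let $F_l$ be the restricted product of $K_v$ over those finite places $v$ for which $l$ is the least index maximising $|\lambda_l|_v$. We call the non-trivial groups $E_t$ and $F_l$ \emph{blocks}; their product is $G$. If $j<l$, then $F_l$ involves finitely many places and
\begin{equation}\label{eq:contract}
(\lambda_j/\lambda_l)^mu\to0\quad\text{as }m\to\infty,\text{ for every }u\in F_l.
\end{equation}

To each block $X$ we attach a constant $H_X$ and a probability vector $\omega^X=(\omega_0^X,\dots,\omega_k^X)$. For $X=E_t$ these are
\[
H_X:=(t_0+\dots+t_k)^{\dim_\R X},\qquad\omega^X_i:=t_i/(t_0+\dots+t_k).
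\]
For $X=F_l$, the constant $H_X$ is the factor by which $\lambda_l$ multiplies the measure on $F_l$, and $\omega^X$ is the $l$-th unit vector. Different blocks have different vectors $\omega^X$. The constants of the blocks $F_l$ have product $N$, so $\prod_XH_X=H$.

If $B_0,\dots,B_k\subset X$ are bounded Borel sets of positive measure and $D\supset\sum\lambda_iB_i$ is Borel, then
\begin{equation}\label{eq:BM}
|D|\geq H_X\prod_i|B_i|^{\omega_i^X}.
\end{equation}
In $E_t$ this follows from the Brunn--Minkowski and AM--GM inequalities. In $F_l$ it holds because $D$ contains a translate of $\lambda_lB_l$.

For a set $S$ write $\Per(S):=\{u:S+u=S\}$.

\begin{definition}
A subset of $E_t$ is \emph{standard} if it is a translate of a convex body $C_t$ with $\lambda_iC_t=t_iC_t$ for all $i$. A set $S\subset F_l$ is \emph{standard} if it is non-empty, compact and open, and
\[
(\lambda_j/\lambda_l)(S-S)\subset\Per(S)\quad\text{for all }j\ne l.
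\]
A standard set in a product of blocks is a product of standard sets.
\end{definition}

For standard $S\subset F_l$ the set $\Lambda(S)$ is a translate of $\lambda_lS$. Hence $|\Lambda(S)|=H_X|S|$ for a standard set in any block $X$, and $|\Lambda(\Omega)|=H|\Omega|$ for standard $\Omega\subset G$. Every standard set is the closure of its interior.

\begin{proposition}\label{prop:pattern}
If $S\subset G_f$ is standard and $0\in S$, then $K\cap S$ is a pattern. Every pattern is of the form $K\cap S$ with $S\subset G_f$ standard.
\end{proposition}

\begin{proof}
Consider compact open subgroups $W_l\subset F_l$ satisfying
\[
P_l:=\sum_{j\ne l}(\lambda_j/\lambda_l)W_l\subset W_l,
\]
and let $M:=K\cap\prod W_l$. The closure of $\Lambda(M)$ is $\prod\lambda_lW_l$, so $M$ is tight. The closure of $M_i$ is $P_i\times\prod_{l\ne i}W_l$, with no condition at $i$ if $F_i$ is trivial. So the patterns of $M$ are the sets $K\cap\prod S_l$, where $S_l$ is a non-empty union of cosets of $P_l$ in $W_l$. Such sets $S_l$ are standard.

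If $S=\prod S_l$ is standard and contains $0$, let $W_l$ be the group generated by $S_l$. Then $P_l\subset\Per(S_l)\subset W_l$, which gives the first claim.

For the second, let $M$ be tight with closure $\overline M$, and let $C$ be a product of balls in the spaces $E_t$. The set $\Omega:=C\times\overline M$ satisfies $|\Lambda(\Omega)|=H|\Omega|$. By Lemma \ref{lem:adelic} below, applied to $\one_\Omega$ and $\one_{\Lambda(\Omega)}$, it is standard. Hence $\overline M=\prod W_l$ with $W_l$ as above.
\end{proof}

\begin{proof}[Proof of the converse in Theorem \ref{thm:main}]
Write $\Gamma=K\cap S$ and $\Omega:=C\times S$. Then $\Gamma\cap LC=\iota_L^{-1}(\Omega)$ and $\Lambda(\Gamma\cap LC)\subset\iota_L^{-1}(\Lambda(\Omega))$. Now \eqref{eq:equi} gives the upper bound, and \eqref{eq:direct} gives the lower bound.
\end{proof}

\subsection{Theorem \ref{thm:main} implies Theorem \ref{thm:integer}}

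In this subsection $\lambda_i=q_i/q_0$. After rescaling we write $\Lambda(A)=\sum q_iA$. The two definitions of $H$ agree, since $N=|q_0|$. For $M=\Z$ we have $M_i=g_i\Z$, so up to dilation the patterns are the sets
\[
\Gamma=\{x\in\Z:x\bmod g_i\in U_i\text{ for all }i\}.
\]
The numbers $g_i$ are pairwise coprime; let $g$ be their product. The set $\Lambda(\Gamma)$ is $g$-periodic and is given by the conditions $x\bmod g_i\in q_iU_i$. So it has the same density as $\Gamma$.

Let $A\subset\Gamma$ have least element $\alpha$ and greatest element $\beta$. Let $I(A):=\sum q_i[\alpha,\beta]$, an interval of length $H(\beta-\alpha)$. We count the holes of $A$ and of $\Lambda(A)$:
\[
\nu(A):=|\Gamma\cap[\alpha,\beta]|-|A|,\qquad m(A):=|\Lambda(\Gamma)\cap I(A)|-|\Lambda(A)|.
\]
Then
\begin{equation}\label{eq:holes}
|\Lambda(A)|-H|A|=H\nu(A)-m(A)+\kappa,
\end{equation}
where $\kappa=O(1)$ depends only on $\Gamma$ and on $\alpha,\beta$ modulo $g$.

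\begin{lemma}\label{lem:fill}
There is an integer $T_1\geq1$, depending only on the $q_i$, such that $\Lambda(A)$ contains every $z\in\Lambda(\Gamma)\cap I(A)$ at distance at least $\ell:=T_1(\nu(A)+1)$ from both ends of $I(A)$.
\end{lemma}

\begin{proof}
Write $z=\sum q_ix_i$ with $x_i\in\Gamma$, and also $z=\sum q_iy_i$ with real $y_i\in[\alpha+\ell/H,\beta-\ell/H]$. The solutions congruent to $x$ modulo $g$ form a translate of a fixed lattice of full rank in the hyperplane of all real solutions. So we may assume $x_i=y_i+O(1)$.

Fix an integer vector $u$ with $\sum q_iu_i=0$ and all $u_i\neq0$. For large $T_1$, the solutions $x+jgu$ with $0\leq j\leq(k+1)\nu(A)$ have all coordinates in $\Gamma\cap[\alpha,\beta]$. Each hole of $A$ occurs in at most $k+1$ of them, so one of them has all coordinates in $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:integer} given Theorems \ref{thm:main} and \ref{thm:rank}]
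Put $\delta:=1/(100T_1)$ and take $\eps,n_0$ from Theorem \ref{thm:main}. Increase $n_0$ so that \eqref{eq:direct} holds with error at most $\delta|A|$ for $|A|\geq n_0$. For large $T$ we may assume, after an affine map, that $A\subset\Gamma$ and $\nu:=\nu(A)\leq\delta|A|$. Then $\beta-\alpha\geq3\ell$.

Suppose that $\nu>T(b+1)$. We shorten $A$ until its holes form a positive proportion of it. Choose a multiple $\Delta\geq0$ of $g$ such that $\beta':=\beta-\Delta$ satisfies $3\ell\leq\beta'-\alpha<3\ell+g$, and put
\[
A':=\big(A\cap[\alpha,\alpha+\ell]\big)\cup\big(\Gamma\cap(\alpha+\ell,\beta'-\ell)\big)\cup\big((A\cap[\beta-\ell,\beta])-\Delta\big).
\]
Then $\nu':=\nu(A')\leq\nu$ and $\ell/g-O(1)\leq|A'|\leq8T_1\nu$.

A sum within $\ell$ of an end of $I(A)$ uses only elements within $\ell$ of $\alpha$ or $\beta$. So $\Lambda(A)$ and $\Lambda(A')$ have the same holes in these end zones, up to translation. By Lemma \ref{lem:fill}, $\Lambda(A)$ has no other holes, so $m(A')\geq m(A)$. Now \eqref{eq:holes} gives
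\[
|\Lambda(A')|-H|A'|\leq b-H(\nu-\nu').
\]
For large $T$ we have $|A'|\geq n_0$ and $b\leq\min(\eps,\delta)|A'|$. Hence $\nu-\nu'\leq2\delta|A'|$ by \eqref{eq:direct}. Also, by Theorem \ref{thm:main}, $A'\subset z+w(\Gamma'\cap I')$ for a pattern $\Gamma'\subset\Z$ and an interval $I'$ with $|\Gamma'\cap I'|\leq(1+\delta)|A'|$.

Two points of $A'$ differ by $g$, so $g/w\in\Z$ and the set $z+w\Gamma'$ is $g^2$-periodic. It contains a stretch of $\Gamma$ longer than $g^2$, and hence all of $\Gamma$. Since the interval $z+wI'$ contains $\alpha$ and $\beta'$, we get $\nu'\leq\delta|A'|$. Altogether $\nu\leq3\delta|A'|\leq24\delta T_1\nu<\nu$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:periodic}]
Progressions show that $e(n)\leq0$. So for large $n$ a minimiser may be taken inside a pattern $\Gamma$ with $\nu(A)\leq T$. Then $m(A)=O(1)$ by Lemma \ref{lem:fill}, and $e(n)$ is bounded below by \eqref{eq:holes}. Inserting a full period of $\Gamma$ in the middle of $A$ changes none of $\nu$, $m$, $\kappa$. A period has between $1$ and $g$ elements, so $e(n+g!)\leq e(n)$ for large $n$. Thus the integers $e(n)$ are eventually constant on each residue class modulo $g!$.
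\end{proof}

\section{Reduction to the case of a function on the adeles}\label{sec:reduction}

We shall derive Theorems \ref{thm:main} and \ref{thm:rank} from the following statement.

\begin{lemma}\label{lem:adelic}
Let $f,h:G^r\to[0,\infty)$ be Borel functions, where $f$ is bounded, has compact support and has positive integral. Suppose that
\[
h(\lambda_0x_0+\dots+\lambda_kx_k)\geq\max_if(x_i)\quad\text{whenever all }f(x_i)>0.
\]
Then $\int h\geq H^r\int f$. If $r=1$ and equality holds, then $f=c\one_\Omega$ and $h=c\one_{\Lambda(\Omega)}$ almost everywhere, for some $c>0$ and some standard $\Omega\subset G$.
\end{lemma}

Fix a non-principal ultrafilter on $\mathbb N$. In this section, objects are sequences indexed by $n$ unless they are called fixed; the index is usually suppressed. Sequences that agree for almost all $n$ are identified, and limits and the symbols $O$, $o$ are taken along the ultrafilter. For a sequence of sets $Y$, the notation $y\in Y$ means $y_n\in Y_n$. An identity valid for all $y\in Y$ holds, for almost all $n$, simultaneously on the whole of $Y_n$, since otherwise we could choose a sequence of counterexamples.

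Throughout, $A$ is a sequence of finite subsets of $\C$ with
\[
0\in A,\qquad|A|\to\infty,\qquad|\Lambda(A)|=O(|A|).
\]
Let $V$ be the $K$-vector space spanned by the sequences $a\in A$. A sequence of sets is \emph{bounded} if it lies in $\mu_1A+\dots+\mu_sA$ for some fixed $s$ and fixed $\mu_i\in K$. Sums, finite unions and fixed $K$-multiples of bounded sets are bounded.

\subsection{Freiman's theorem and coordinates}

The next lemma is a standard application of sumset calculus.

\begin{lemma}\label{lem:calculus}
Every bounded set has size $O(|A|)$.
\end{lemma}

\begin{proof}
Let $R$ be the set of fixed $\mu$ with $|A+\mu A|=O(|A|)$. It contains $\lambda_1,\dots,\lambda_k$. The Pl\"unnecke--Ruzsa inequality for different summands \cite{Ruzsa} states that $|B_1+\dots+B_s|\leq|A|\prod_i(|A+B_i|/|A|)$. So it suffices to show that $R$ is a field.

The same inequality gives $|\lambda_1A+\lambda_1A|=O(|A|)$, so $1\in R$, and it then shows that $R$ is closed under addition. Closure under inversion is clear. Closure under negation follows from $|A-B|\leq|A+B|^3/(|A||B|)$. Closure under multiplication follows from the triangle inequality $|A-\mu\mu'A|\,|A|\leq|A-\mu A|\,|A-\mu'A|$. For the last two inequalities see \cite[Chapter 2]{TV}.
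\end{proof}

Let $\cB_s(L):=s^{-1}\cB(s^2L)$. For a sequence of integers $L\to\infty$, let $K(L)$ be the $K$-vector space of sequences that lie in $\cB_s(L)$ for some fixed $s$.

\begin{lemma}\label{lem:coordinate}
There are integers $L\to\infty$, an element $w\in V$ and a $K$-linear map $p:V\to K(L)$ such that
\begin{itemize}
\item on every bounded set $Y$, the map $p$ is induced by maps $Y_n\to\cB_s(L_n)$ with $s$ fixed;
\item $\cB(L)w$ is bounded, and $p(\xi w)=\xi$ for all $\xi\in K(L)$.
\end{itemize}
\end{lemma}

\begin{proof}
The set $\bigcup_i\theta_iA$ has bounded doubling by Lemma \ref{lem:calculus}. By Freiman's theorem it lies in a progression
\[
P=\{x_1v_1+\dots+x_mv_m:x_j\in\Z,\ |x_j|\leq L_j\}
\]
of fixed rank $m$ and size $O(|A|)$. Take $m$ as small as possible. In a torsion-free group, a non-proper progression of rank $m\geq2$ lies in a progression of smaller rank that is at most $O_m(1)$ times larger \cite[Theorem 3.40]{TV}. So for each fixed $s$ the sums with $|x_j|\leq sL_j$ are distinct. We may assume that $L:=L_1\to\infty$.

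The coordinate $x_1$ therefore extends to a $\Q$-linear map $\varphi$ on the $\Q$-span of the sequences in $P$, and this span contains $V$. Define $p(x)$ by
\[
\Tr(\theta p(x))=\varphi(\theta x)\quad\text{for all fixed }\theta\in K,
\]
where $\Tr$ is the trace from $K$ to $\Q$. The trace form is non-degenerate, so $p$ is well defined and $K$-linear. On a bounded set the numbers $\varphi(\theta_ix)$ are $O(L)$ and have a fixed denominator. This gives the first property.

For the second we use a pigeonhole argument from \cite{KP2}. Fix $J$ with $J|A|>|P+P|$. If $x$ is an integer with $|x|\leq L/J$, the sets $A+jxv_1$ with $0\leq j\leq J$ lie in $P+P$, so two of them meet. Thus $jxv_1\in A-A$ for some $1\leq j\leq J$. Put $w_0:=J!\,v_1$. It follows that $\{xw_0:|x|\leq L\}$ is bounded, and so is $\cB(L)w_0$.

Let $\zeta:=p(w_0)$. It is non-zero because $\Tr\zeta=J!$. By additivity and induction on the coordinates of $\xi$, we have $p(\xi w_0)=\xi\zeta$ for $\xi\in\cB(L)$. In particular both $\zeta$ and $L\zeta$ lie in $K(L)$. So $\zeta$ has bounded size and bounded denominator, and hence is a fixed element of $K$. Take $w:=w_0/\zeta$.
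\end{proof}

Put $\tau(x):=x-p(x)w$. This is a $K$-linear map from $V$ to $\ker p$. If $Y$ is bounded, then $\tau(Y)+\cB(L)w$ is bounded and all its sums are distinct, so
\begin{equation}\label{eq:transversal}
|\tau(Y)|=O(|A|/L^d).
\end{equation}
On the other hand, $x$ is determined by $p(x)$ and $\tau(x)$, so $|A|=O(L^d|\tau(A)|)$. Consequently $|\Lambda(\tau(A))|=|\tau(\Lambda(A))|=O(|\tau(A)|)$. If $|\tau(A)|\to\infty$, we can apply Lemma \ref{lem:coordinate} again, now to $\tau(A)$.

After $r$ such steps we obtain a decomposition
\begin{equation}\label{eq:decomp}
x=p_1(x)w_1+\dots+p_r(x)w_r+\tau_r(x),
\end{equation}
with $K$-linear maps $p_j:V\to K(L_j)$ and $\tau_r$, where now $L_j$ denotes the length produced at step $j$. For bounded $Y$ we have $|\tau_r(Y)|=O(|A|/\prod L_j^d)$.

\subsection{Lemma \ref{lem:adelic} implies Theorem \ref{thm:rank}}\label{sec:limit}

Given \eqref{eq:decomp}, let $\pi_n(x):=(\iota_{L_j}(p_j(x)))_{j\leq r}\in G^r$. The image of a bounded set under $\pi_n$ stays in a fixed compact set. So $\pi:=\lim\pi_n$ is a well-defined $K$-linear map $V\to G^r$.

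For bounded $Y$, consider the weak limit of the measures $|A|^{-1}\sum_{y\in Y_n}\delta_{\pi_n(y)}$. Its mass is $\lim|Y|/|A|$. By a diagonal argument, $\pi(Y)$ is compact and contains its support. The tuple $(p_1,\dots,p_r)$ takes each value $O(|A|/\prod L_j^d)$ times on $Y$. So by \eqref{eq:equi} the limit measure has a bounded density, which we call $f_Y$. Almost everywhere we have
\[
f_Y\leq f_{Y'}\ \text{ if }Y\subset Y',\qquad f_{\theta Y+x}(\theta z+\pi(x))=f_Y(z)\ \text{ for }\theta\in K^*,\ x\in V.
\]
The second identity uses the product formula.

Put $f:=f_A$ and $h:=f_{\Lambda(A)}$, so that $\int f=1$. For every $i$ and every choice of points $y_j\in\pi(A)$, $j\neq i$, we get
\begin{equation}\label{eq:density}
h\Big(\lambda_ix+\sum_{j\ne i}\lambda_jy_j\Big)\geq f(x)\quad\text{for almost every }x.
\end{equation}

To make this hold everywhere, take compact neighbourhoods $U_m$ shrinking to $0$. The averages of $f$ over $z+U_m$, and of $h$ over $z+\lambda_iU_m$, converge in $L^1$ to $f$ and $h$. After passing to a subsequence they converge almost everywhere. Redefine $f$ as the lower limit of its averages, and $h$ as the largest of the $k+1$ lower limits of its averages. Now $f$ vanishes outside $\pi(A)$, and averaging \eqref{eq:density} shows that $f,h$ satisfy the hypothesis of Lemma \ref{lem:adelic}. Therefore
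\begin{equation}\label{eq:Hr}
\lim|\Lambda(A)|/|A|=\int h\geq H^r.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
Suppose that $A_n$ is a counterexample with $T=n$. Then $|A_n|>n$, and we may assume $0\in A_n$. By \eqref{eq:Hr} we cannot perform $r+1$ steps. So the process stops after some $r'\leq r$ steps, with $|\tau_{r'}(A)|=O(1)$. By \eqref{eq:decomp}, for some fixed $s$,
\[
A\subset\tau_{r'}(A)+\sum_{j\leq r'}s^{-1}w_j\cB(s^2L_j),\qquad\prod_{j\leq r'}L_j^d=O(|A|).
\]
This contradicts the choice of $A_n$.
\end{proof}

\subsection{Lemma \ref{lem:adelic} implies Theorem \ref{thm:main}}

\begin{proof}[Proof of the first part of Theorem \ref{thm:main}]
Suppose that for some $\delta>0$ the conclusion fails for sets $A_n\ni0$ with $|A_n|\geq n$ and $|\Lambda(A_n)|\leq(H+1/n)|A_n|$. Apply Section \ref{sec:limit} with one coordinate $p$. We have equality in \eqref{eq:Hr}, so
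\[
f=c\one_\Omega,\qquad h=c\one_{\Lambda(\Omega)},\qquad c|\Omega|=1,
\]
for a standard set $\Omega=\prod_X\Omega_X$. We recover $A$ in several steps.

\medskip
\textbf{Step 1:} $\pi(A)=\Omega$.

We know that $\Omega\subset\pi(A)$. Let $y\in\pi(A)$. Since $\Omega$ is the closure of its interior and $\Lambda(\Omega)$ is closed, \eqref{eq:density} gives
\[
\lambda_jy+\sum_{i\ne j}\lambda_i\Omega\subset\Lambda(\Omega)\quad\text{for every }j.
\]
In a block $X=E_t$ we may cancel convex bodies, and we get $y_X\in\Omega_X$. In a block $X=F_l$ take $j=l$. We have $\Lambda(\Omega_X)=\lambda_l\Omega_X+\sum_{i\ne l}\lambda_is$ for any $s\in\Omega_X$, so again $y_X\in\Omega_X$.

\medskip
\textbf{Step 2:} Almost periods.

Let $\Pi:=\{u\in V:|A\triangle(A+u)|=o(|A|)\}$. This is a group contained in $A-A$. We claim that for $a,a'\in A$ and $i\ne j$,
\begin{equation}\label{eq:period}
(\lambda_j/\lambda_i)\,\pi(a-a')\in\Per(\Omega)\quad\Longrightarrow\quad(\lambda_j/\lambda_i)(a-a')\in\Pi.
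\end{equation}
Indeed, $Y:=\lambda_iA+\lambda_ja$ and $Y':=\lambda_iA+\lambda_ja'$ are subsets of $\Lambda(A)$. They have the same image under $\pi$, of measure $|\Omega|$. Since $h\leq c$, we get $\lim|Y\cup Y'|/|A|\leq c|\Omega|=1$. Thus $|Y\triangle Y'|=o(|A|)$, as claimed.

Let $Z:=(A-A)\cap\ker\pi$. By \eqref{eq:period}, both $\lambda_1Z$ and $\lambda_1^{-1}Z$ lie in $\Pi\cap\ker\pi$, which lies in $Z$. So $Z\subset\lambda_1Z\subset\Pi$. Hence $Z=\Pi\cap\ker\pi$, and $Z$ is a group.

\medskip
\textbf{Step 3:} The map $p$ is injective on $A$.

Suppose that $u\in A-A$ is non-zero and $p(u)=0$. Then $u\in Z\subset\Pi$. Let $m=m_n$ be the least positive integer with $|A\cap(A+mu)|<|A|/2$; it exists because $A_n$ is finite. Since $u\in\Pi$, this intersection still has at least $|A|/2-o(|A|)$ elements. So all of $u,2u,\dots,mu$ lie in $A-A$, and by induction $p(mu)=0$. Then $mu\in Z\subset\Pi$, contrary to the choice of $m$.

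It follows that $|A|=O(L^d)$. By \eqref{eq:transversal}, $\tau$ takes only finitely many values on $A$.

\medskip
\textbf{Step 4:} $A\subset Kw$.

The limiting distribution of $\tau$ on $A$ is a finitely supported probability measure on a torsion-free group. For $u\in\Pi$ it is invariant under translation by $\tau(u)$, so $\tau(u)=0$.

Suppose that $a,a'\in A$ and that $\pi(a)$, $\pi(a')$ differ at most in one block $F_l$. Since $\Omega$ is standard, the hypothesis of \eqref{eq:period} holds with $i=l$. Therefore $\tau(a)=\tau(a')$.

So the images under $\pi$ of the level sets of $\tau$ on $A$ partition $\Omega$ into finitely many closed sets, and membership in these sets depends only on the archimedean coordinates. The archimedean factor of $\Omega$ is connected, so there is only one level set. Since $\tau(0)=0$, we have $a=p(a)w$ for all $a\in A$. Dividing by $w$, we assume from now on that $A\subset K$ and $\pi_n=\iota_{L_n}$.

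\medskip
\textbf{Step 5:} $\lim|A|/L^d\geq|\Omega|$.

The group $\ker\pi$ is a vector space over $\Q$, and each of its elements lies in $\cB(L)$ for almost all $n$. Fix $J$ with $|A+\cB(L)|\leq J|A|$. Among any $J+1$ translates of $A$ by elements of $\ker\pi$, two meet. So $Z$ has index at most $J$ in $\ker\pi$. A divisible group has no proper subgroup of finite index, so $\ker\pi=Z\subset\Pi$.

Fix $\eta>0$. By a diagonal argument there is a fixed neighbourhood $U$ of $0$ in $G$, the product of a ball and a compact open subgroup, such that for almost all $n$
\[
|A\cap(A+\xi)|\geq(1-\eta)|A|\quad\text{for all }\xi\in\iota_L^{-1}(U).
\]
Sum this over $\xi$ and use \eqref{eq:equi}. The number of pairs $(a,a')\in A^2$ with $\iota_L(a-a')\in U$ is at least $(1-\eta-o(1))|A|L^d|U|$. Since $f\leq c$, it is at most $(c|U|+o(1))|A|^2$. As $1/c=|\Omega|$ and $\eta$ is arbitrary, the claim follows.

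\medskip
\textbf{Step 6:} Conclusion.

By Step 1 we may translate $A$ by one of its elements so that $\Omega=C\times S$, where $C$ is an adapted body with centroid $0$ and $0\in S$. By Proposition \ref{prop:pattern}, $\Gamma:=K\cap S$ is a pattern. Fix $\eta>0$ with $(1+\eta)^d<1+\delta$. The set $(1+\eta)C\times S$ is a neighbourhood of $\pi(A)$, so for almost all $n$
\[
A\subset\Gamma\cap(1+\eta)LC.
\]
By \eqref{eq:equi} the right-hand side has $((1+\eta)^d|\Omega|+o(1))L^d$ elements, which is less than $(1+\delta)|A|$ by Step 5. By the converse part of the theorem, its sum of dilates is $H+o(1)$ times as large. So $A_n$ satisfies the conclusion for almost all $n$, a contradiction.
\end{proof}

\section{The case of a function on the adeles}\label{sec:adeles}

We prove Lemma \ref{lem:adelic} by adding one block at a time. List the blocks in the order $F_k,F_{k-1},\dots,F_0$, followed by the $E_t$ in any order. Below, $G'$ is the product of an initial segment of this list and $H'$ is the product of the corresponding constants $H_X$. The empty segment gives a single point of measure $1$. Equalities between measurable sets or functions are understood up to null sets.

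\begin{proposition}\label{prop:sets}
Let $B\subset G'$ be a relatively compact Borel set of positive measure, and let $D\supset\Lambda(B)$ be Borel. Then $|D|\geq H'|B|$. If equality holds, then $B=\Omega$ and $D=\Lambda(\Omega)$ for a standard set $\Omega$.
\end{proposition}

We use two facts. The first is the equality case of the Brunn--Minkowski inequality \cite{HM,HO}: if Borel sets $B,B'\subset\R^m$ of positive finite measure satisfy $|B+B'|^{1/m}=|B|^{1/m}+|B'|^{1/m}$, then they agree with homothetic convex bodies up to null sets.

The second is that if $B_i$ agrees with a standard set $\Omega_i$ up to a null set, then
\begin{equation}\label{eq:interior}
\sum\lambda_iB_i\supset\sum\lambda_i\operatorname{int}\Omega_i,
\end{equation}
because each point on the right has a set of representations of positive measure. The right-hand side is open, dense and of full measure in $\sum\lambda_i\Omega_i$. In particular, the claim about $D$ in Proposition \ref{prop:sets} follows from the claim about $B$.

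The next lemma passes from sets to functions. The inequality in it is a version of \cite[Lemma 4.1]{KP2}. The equality statement is where the distinctness of the vectors $\omega^X$ is used.

\begin{lemma}\label{lem:functions}
Assume Proposition \ref{prop:sets} for $G'$, and let $\omega$ be a probability vector. Let $f,h:G'\to[0,\infty]$ be Borel, where $f$ is bounded, has compact support and has positive integral. Suppose that
\[
h\Big(\sum\lambda_ix_i\Big)\geq\prod f(x_i)^{\omega_i}\quad\text{whenever all }f(x_i)>0.
\]
Then $\int h\geq H'\int f$. If equality holds and $\omega\ne\omega^X$ for every block $X$ of $G'$, then $f=c\one_\Omega$ and $h=c\one_{\Lambda(\Omega)}$ for some $c>0$ and some standard $\Omega$.
\end{lemma}

\begin{proof}
For $s>0$ let $B_s:=\{f>s\}$ and $D_s:=\{h>s\}$. Then $\Lambda(B_s)\subset D_s$, so $|D_s|\geq H'|B_s|$. Integration over $s$ gives the inequality.

Assume equality, and let $c$ be the essential supremum of $f$. For almost every $s>c$ the set $D_s$ is null. For almost every $s\in(0,c)$ we have $B_s=\Omega^s$ and $D_s=\Lambda(\Omega^s)$ with $\Omega^s$ standard; call such $s$ good. The sets $\Omega^s$ decrease with $s$. It remains to show that, for each block $X$, the measure of the factor $\Omega^s_X$ does not depend on $s$.

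Choose $j$ such that $\alpha:=\omega_j^X$ and $\beta:=\omega_j$ are different. Suppose that $s$, $s'$ and $s'':=s^\beta(s')^{1-\beta}$ are good. The hypothesis gives $\lambda_jB_s+\sum_{i\ne j}\lambda_iB_{s'}\subset D_{s''}$. By \eqref{eq:interior} and taking closures,
\[
\lambda_j\Omega^s+\sum_{i\ne j}\lambda_i\Omega^{s'}\subset\Lambda(\Omega^{s''}).
\]
Project to $X$ and apply \eqref{eq:BM}. This yields $|\Omega_X^s|^\alpha|\Omega_X^{s'}|^{1-\alpha}\leq|\Omega_X^{s''}|$.

Extend $\gamma(\sigma):=\log|\Omega_X^{\exp\sigma}|$ to a monotone function on $(-\infty,\log c)$. For every real $\eta$ we have shown that
\[
\alpha\,\gamma(\sigma+(1-\beta)\eta)+(1-\alpha)\,\gamma(\sigma-\beta\eta)\leq\gamma(\sigma)
\]
for almost all $\sigma$ for which the terms are defined. Integrate over $\sigma$ between two continuity points $\sigma_1<\sigma_2$ of $\gamma$. As $\eta\to0$ we obtain
\[
\eta(\alpha-\beta)(\gamma(\sigma_2)-\gamma(\sigma_1))\leq o(|\eta|).
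\]
Since $\eta$ may have either sign, $\gamma$ is constant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sets}]
The statement is trivial for a point. Assume it for $G'$, and let $X$ be the next block. For $B,D\subset G'\times X$ denote by $B_x,D_x\subset X$ the fibres over $x\in G'$. By \eqref{eq:BM}, the functions $f(x):=|B_x|$ and $h(x):=|D_x|/H_X$ satisfy the hypothesis of Lemma \ref{lem:functions} with $\omega=\omega^X$. Hence $|D|\geq H'H_X|B|$.

Assume equality. Then $f=c\one_\Omega$ and $h=c\one_{\Lambda(\Omega)}$ for a standard $\Omega\subset G'$. So for almost every $(x_0,\dots,x_k)\in\Omega^{k+1}$, writing $z:=\sum\lambda_ix_i$, we have
\begin{equation}\label{eq:fibres}
|B_{x_i}|=c,\qquad|D_z|=H_Xc,\qquad\sum\lambda_iB_{x_i}\subset D_z.
\end{equation}
We must show that almost all fibres $B_x$ with $x\in\Omega$ are one and the same standard set.

\medskip
\textbf{Case 1:} $X=F_l$.

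Here $G'$ is the product of the blocks $F_j$ with $j>l$; write $\Omega=\prod\Omega_j$ accordingly. Put $\mu_j:=\lambda_j/\lambda_l$. By \eqref{eq:fibres},
\[
\lambda_l^{-1}D_z=B_{x_l}+\sum_{j\ne l}\mu_jb_j\quad\text{for every choice of }b_j\in B_{x_j}.
\]
So $B_{x_l}$ is invariant, up to null sets, under translation by each element of $\mu_j(B_{x_j}-B_{x_j})$. By Steinhaus' theorem this set is a neighbourhood of $0$. Hence for almost every $x\in\Omega$ the fibre $B_x$ agrees with a compact open set $S_x$. Since $S_y-S_y\subset B_y-B_y$, we get
\begin{equation}\label{eq:Sper}
\mu_j(S_y-S_y)\subset\Per(S_x)\quad\text{for }j\ne l\text{ and almost all }x,y\in\Omega.
\end{equation}
There are countably many compact open sets, and $x\mapsto S_x$ is measurable. Choose a point $s(S)$ in each non-empty compact open set $S$. For almost all tuples, the set $S_{x_l}+\sum_{j\ne l}\mu_js(S_{x_j})$ depends only on $z$.

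Fix a block $F_j$ of $G'$ and $u\in\Omega_j-\Omega_j$. Since $\Omega_j$ is standard,
\[
u':=(\lambda_l/\lambda_j)u\in\Per(\Omega_j)\subset\Omega_j-\Omega_j.
\]
Adding $u$ to $x_l$ has the same effect on $z$ as adding $u'$ to $x_j$. Therefore
\[
S_{x+u}+\mu_js(S_y)=S_x+\mu_js(S_{y+u'})
\]
for almost all $x\in\Omega\cap(\Omega-u)$ and $y\in\Omega$. We conclude that if $S_{y+u'}=S_y$ on a set of positive measure, then $S_{x+u}=S_x$ for almost all $x\in\Omega\cap(\Omega-u)$. The latter set has positive measure.

By \eqref{eq:contract}, the elements $u_m:=(\lambda_l/\lambda_j)^mu$ tend to $0$. Translation is continuous in measure, so for large $m$ we have $S_{y+u_m}=S_y$ on a set of positive measure. Downward induction on $m$ now gives $S_{x+u}=S_x$ for almost all $x\in\Omega\cap(\Omega-u)$. As $j$ and $u$ were arbitrary, $S_x$ is almost everywhere constant by Fubini's theorem. It is standard by \eqref{eq:Sper}.

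\medskip
\textbf{Case 2:} $X=E_t$.

By \eqref{eq:fibres} there is equality in the Brunn--Minkowski inequality. So for almost every tuple the sets $t_i^{-1}\lambda_iB_{x_i}$ are translates of one convex body. By Fubini's theorem there is a convex body $C$ with centroid $0$ such that $\lambda_iC=t_iC$ for all $i$ and $B_x=C+\varphi(x)$ for almost all $x\in\Omega$. Here $\varphi(x)$ is the centroid of $B_x$, a bounded measurable function.

The centroid of $D_z$ is $\sum\lambda_i\varphi(x_i)$, so this sum depends only on $z$. Write $\partial_u\varphi(x):=\varphi(x+u)-\varphi(x)$, defined on $\Omega\cap(\Omega-u)$. If $i\ne j$ and $\lambda_iu=\lambda_ju'$, then
\begin{equation}\label{eq:cauchy}
\lambda_i\,\partial_u\varphi(x)=\lambda_j\,\partial_{u'}\varphi(y)
\end{equation}
for almost all $x,y$ in the respective domains. When both domains have positive measure, both sides are therefore constant. We show that $\varphi$ depends on none of the coordinates.

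Let $Y=F_l$ be a block of $G'$ and let $u'\in\Omega_Y-\Omega_Y$. Choose $j\ne l$ and put $u:=(\lambda_j/\lambda_l)u'$. Then $u\in\Per(\Omega)$, so $\partial_u\varphi$ is defined on all of $\Omega$ and has integral $0$. By \eqref{eq:cauchy} with $i=l$ it is constant, hence zero, and then $\partial_{u'}\varphi=0$. So $\varphi$ does not depend on the coordinate in $Y$.

Now let $Y=E_{t'}$ be a block of $G'$, so that $t'\ne t$. For all small $u\in Y$ the function $\partial_u\varphi$ equals a constant $\psi(u)$, by \eqref{eq:cauchy}. The function $\psi$ is bounded and additive near $0$, so it is the restriction of an $\R$-linear map $\psi:E_{t'}\to E_t$. By \eqref{eq:cauchy} with $i=0$ we have $\psi(\lambda_ju)=\lambda_j\psi(u)$ for all $j$. Choose $j$ with $t'_j\ne t_j$. The eigenvalues of $\lambda_j$ have modulus $t'_j$ on $E_{t'}$ and modulus $t_j$ on $E_t$, so $\psi=0$. Since $\Omega_Y$ is convex, $\varphi$ does not depend on the coordinate in $Y$ either.

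Thus $\varphi$ is constant and $B=\Omega\times(C+\varphi)$ is standard.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:adelic}]
The hypothesis of Lemma \ref{lem:functions} holds for every probability vector $\omega$. For $r=1$, apply that lemma to $G'=G$ with a vector $\omega$ different from all the $\omega^X$.

For general $r$, note that \eqref{eq:BM} holds in $X^r$ with the constant $H_X^r$. The inequalities in Lemma \ref{lem:functions} and Proposition \ref{prop:sets} used nothing about the blocks except \eqref{eq:BM}. So the same induction gives $\int h\geq H^r\int f$ on $G^r$.
\end{proof}

\end{document}
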